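# Flatness of the semilinear heat and Navier–Stokes equations in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the semilinear heat equation and the Navier–Stokes equations with no-slip walls are flat, on any smooth bounded domain and for any open control region. Near every Gevrey trajectory, however large, the trajectories are in one-to-one correspondence with arbitrary Gevrey curves. The correspondence is time-invariant and uses only time derivatives at the current instant. For the heat equation every Gevrey order $1<s<2$ is allowed, and the bound 2 cannot be raised. For linear parabolic systems with infinitely many inputs, flatness is equivalent to null controllability with exponential cost. Keeping $N$ derivatives in the parameterization gives an error $O(e^{-cN})$.

## 1. Introduction

Null controllability of the heat equation was established on an interval by Fattorini and Russell (1971), and on general domains by Lebeau and Robbiano (1995) and Fursikov and Imanuvilov (1996). Carleman estimates also give local controllability of the Navier–Stokes equations, see Fernández-Cara et al. (2004). These results produce one control for each admissible pair of endpoints.

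*Flatness*, in the sense of Fliess et al. (1995), asks for more: all trajectories should be expressed through the derivatives of one unconstrained function, the flat output. Laroche et al. (2000) obtained such a description for the 1-D heat equation, and Martin, Rosier and Rouchon (2013) deduced null controllability from it. Linear extensions cover boxes, cylinders, networks and rough 1-D coefficients (Meurer 2011; Martin et al. 2014, 2016; Woittennek and Mounier 2010). Nonlinear equations were treated in one space dimension (Lynch and Rudolph 2002; Schörkhuber et al. 2013; Laurent and Rosier 2020). These works rely on a one-dimensional or product structure. We know of no flatness result for a nonlinear parabolic equation on a general domain of dimension at least two.

Let $\Omega\subset\mathbb R^d$ be a smooth bounded connected open set. Let $\omega\subset\Omega$ and $\Gamma\subset\partial\Omega$ be nonempty and (relatively) open, and let $f$ be a real entire function of $1+d$ variables, for instance a polynomial. We study the heat equation with interior control ($d\ge1$),
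$$\theta_t-\Delta\theta=f(\theta,\nabla\theta)+u,\qquad \theta|_{\partial\Omega}=0,\qquad \operatorname{supp}u\subset\overline\omega, \tag{1}$$
the heat equation with boundary control ($d\ge2$),
$$\theta_t-\Delta\theta=f(\theta,\nabla\theta),\qquad \theta|_{\partial\Omega\setminus\Gamma}=0,\qquad \theta|_\Gamma=u, \tag{2}$$
and the Navier–Stokes equations ($d=2,3$),
$$v_t-\Delta v+(v\cdot\nabla)v+\nabla p=u,\quad \operatorname{div}v=0,\quad v|_{\partial\Omega}=0,\quad \operatorname{supp}u\subset\overline\omega. \tag{3}$$

**We prove that all three systems are flat**, with no geometric condition and no smallness condition on the trajectories. We first give an abstract criterion for flatness (section 2), then verify it for (1)–(3) (section 3, Theorem 2). Next we relate the admissible Gevrey orders to the cost of null controls (section 4). Finally we estimate the truncation error (section 5).

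The proof uses a quadratically convergent iteration with approximate right inverses, as in Moser (1966) and Zehnder (1975). The use of *local* right inverses comes from Gromov (1986). Such iterations give solutions, whereas flatness requires coordinates on the set of solutions. We therefore realize each step as an exactly invertible shear, which borrows input directions that hardly act on the state. This device is a nonlinear relative of Whitehead's lemma and the Eilenberg swindle.

Our flat output takes values in an infinite-dimensional space. It depends on the nonlinearity and on a bound for the trajectories, and it is of infinite order rather than a boundary trace. Infinitely many inputs are needed, so scalar boundary control of a rod is not covered.

In the sequel $s>1$ is fixed. Spaces are real and are complexified when needed, and all holomorphic maps send real points to real points. A *jet* in a Banach space $X$ is a sequence $\mathbf w=(w_k)_{k\ge0}$. We set
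$$\|\mathbf w\|_\sigma=\sum_{k\ge0}\frac{\sigma^{sk}}{k!^s}\|w_k\|,\qquad (D\mathbf w)_k=w_{k+1}.$$
The jets of finite norm form a Banach space $\mathcal G_\sigma(X)$, whose open ball of radius $r$ about $0$ is $B_\sigma(r)$. For a smooth curve $w$, $\|w\|_\sigma$ is the supremum over $t$ of the norm of $(w^{(k)}(t))_k$. The curve is *Gevrey of order $s$* when this is finite for some $\sigma>0$. The binomial formula and $\sum a_i^s\le(\sum a_i)^s$ give
$$\sum_{m\ge0}\frac{\sigma^{sm}}{m!^s}\|D^m\mathbf w\|_\delta\le\|\mathbf w\|_{\sigma+\delta}. \tag{4}$$
Leibniz's rule gives $\|\phi w\|_\sigma\le\|\phi\|_\sigma\|w\|_\sigma$ for scalar $\phi$.

A *differential operator of order $N$* is a holomorphic function of $(w_0,\dots,w_N)$. It acts on curves and, by the chain rule, on jets. A *local operator* is a holomorphic map from an open subset of $\mathcal G_\sigma(X)$ to $\mathcal G_{\sigma'}(Y)$ which is a uniform limit of differential operators. It sends smooth curves to smooth curves and commutes with time translations. Its value at time $t$ depends only on the jet at time $t$.

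## 2. A criterion for flatness

Let $X,V,Y$ be separable Hilbert spaces. We gather the state and the input in one variable $w\in X$ and consider
$$E(w):=\frac{d}{dt}(JKw)-\mathcal Aw-F(Kw)=0. \tag{5}$$
We assume throughout that:

- $J:V\to Y$ is bounded and $K:X\to V$ is compact;
- $\mathcal A:X\to Y$ is bounded and $\dim\ker\mathcal A=\infty$;
- $F:V\to Y$ is entire and bounded on bounded sets.

**Definition.** System (5) is *flat in Gevrey order $s$* if the following holds for all $M>0$ and $0<3\delta<\sigma\le1$. Put $\mathcal S=\{\mathbf w\in B_\sigma(M):E(\mathbf w)=0\}$. There are a Hilbert space $Z$, a number $\varepsilon>0$ and local operators
$$\Lambda:B_{\sigma-2\delta}(M+3)\to\mathcal G_{\sigma-3\delta}(Z),\qquad \Phi:\mathcal O\to B_{\sigma-2\delta}(M+3).$$
The operator $\Lambda$ is also bounded and holomorphic from $B_\sigma(M+1)$ to $\mathcal G_{\sigma-\delta}(Z)$. The set $\mathcal O$ is the $\varepsilon$-neighbourhood of $\Lambda(\mathcal S)$ in $\mathcal G_{\sigma-\delta}(Z)$, and
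$$\Phi(\Lambda\mathbf w)=\mathbf w\quad(\mathbf w\in\mathcal S),\qquad E(\Phi\mathbf y)=0,\quad\Lambda(\Phi\mathbf y)=\mathbf y\quad(\mathbf y\in\mathcal O).$$

Thus every trajectory of norm less than $M$ is recovered from its *flat output* $y=\Lambda w$. Every curve near $y$ is in turn the flat output of a trajectory.

Our criterion asks that the linearized equation be solvable with a short memory $T$. For a power series $\xi(t)=\sum\xi_it^i$ write $|\xi|_T=\sum\|\xi_i\|T^i$.

**Condition $(H_\beta)$.** For every $M>0$ there is $C$ such that, for every $T\in(0,1]$, there is a holomorphic map $\rho(\xi,g)\in X$ with the following properties.

- It is defined for $X$-valued $\xi$ with $|\xi|_T<M$ and $Y$-valued $g$ with $|g|_T<\infty$.
- It is linear in $g$, and $\|\rho(\xi,g)\|\le e^{C/T^\beta}|g|_T$.
- For polynomial $\xi$ and $g$, the curve $\psi(t)=\rho(\xi(t+\cdot),g(t+\cdot))$ solves $E'(\xi)\psi=g$ near $t=0$.

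**Lemma 1.** *Let $h$ be a $Y$-valued differential operator, holomorphic on $B_\delta(3r)$ and bounded there by $H$. For every $\sigma>0$, its action on jets is a holomorphic map $B_{\sigma+\delta}(r)\to\mathcal G_\sigma(Y)$ bounded by $11H$.*

*Proof.* Expand $h=\sum h_n$ into homogeneous polynomials. By the Cauchy estimates and polarization, the symmetric $n$-linear form $h_n$ has norm at most $H(e/(3r))^n$. The $m$-th component of its action on $\mathbf w$ is
$$\sum_{m_1+\dots+m_n=m}\frac{m!}{m_1!\cdots m_n!}\,h_n(D^{m_1}\mathbf w,\dots,D^{m_n}\mathbf w).$$
A multinomial coefficient is at most its $s$-th power. By (4) this action therefore has norm at most $H(e/3)^n$ on $B_{\sigma+\delta}(r)$. Sum over $n$. ∎

By Lemma 1, (4) and the Cauchy estimates, we can write
$$E=G\circ K-\mathcal A,\qquad \|G\|+\|G'\|+\|G''\|\le C_r\,\delta^{-s}. \tag{6}$$
Here $G$ maps $B_{\sigma+\delta}(r)\subset\mathcal G_{\sigma+\delta}(V)$ to $\mathcal G_\sigma(Y)$, and $\sigma>0$, $\delta\in(0,1]$ are arbitrary.

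**Lemma 2.** *Assume $(H_\beta)$ and $s<1+1/\beta$, and let $r>0$. There are $C,\gamma>0$ with the following property. If $\delta\in(0,1]$ and $0<\kappa\le\exp(-C\delta^{-\gamma})$, there is a differential operator $R(\mathbf w)\mathbf g$, linear in $\mathbf g$ and of order at most $4\log(1/\kappa)$, such that*
$$\|R(\mathbf w)\mathbf g\|_\sigma\le\kappa^{-1/10}\|\mathbf g\|_{\sigma+\delta},\qquad \|E'(\mathbf w)R(\mathbf w)\mathbf g-\mathbf g\|_\sigma\le\kappa\|\mathbf g\|_{\sigma+\delta}$$
*for all $\sigma>0$ and $\mathbf w\in B_{\sigma+\delta}(r)$.*

*Proof.* Let $C_0$ be the constant in $(H_\beta)$ for $M=3r+4$. Put
$$L=\log(1/\kappa),\qquad n=\lceil3L\rceil,\qquad T=(20C_0/L)^{1/\beta},\qquad \gamma=\frac{s}{1+1/\beta-s}.$$
Then $e^{C_0/T^\beta}=\kappa^{-1/20}$. If $C$ is large, $T(n+1)^{s-1}\le\delta^s/e$, whence
$$\frac{T^i}{i!}\le e^{-i}\frac{\delta^{si}}{i!^s}\qquad(i\le n+1).$$
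So the Taylor polynomial $\Pi\mathbf w=\sum_{i\le n}w_it^i/i!$ satisfies $|\Pi\mathbf w|_T\le\|\mathbf w\|_\delta$. The defect $\Pi^*\mathbf w:=\Pi D\mathbf w-(\Pi\mathbf w)'=w_{n+1}t^n/n!$ satisfies
$$|\Pi^*\mathbf w|_T\le\frac{n+1}{T}e^{-n-1}\|\mathbf w\|_\delta\le\kappa^2\|\mathbf w\|_\delta .$$

Let $R$ be the differential operator $\rho(\Pi\mathbf w,\Pi\mathbf g)$. Its time derivative is $d\rho(\Pi\mathbf w,\Pi\mathbf g)(\Pi D\mathbf w,\Pi D\mathbf g)$. Subtracting the equation in $(H_\beta)$ at $t=0$, we find that $E'(\mathbf w)R(\mathbf w)\mathbf g-\mathbf g$ is the differential operator
$$JK\,d\rho(\Pi\mathbf w,\Pi\mathbf g)(\Pi^*\mathbf w,\Pi^*\mathbf g).$$
On the ball $\|(\mathbf w,\mathbf g)\|_\delta<3(r+1)$, the two operators are $O(\kappa^{-1/20})$ and $O(\kappa^{2-1/20})$, the second by the Cauchy estimates. Conclude by Lemma 1 and linearity in $\mathbf g$, increasing $C$ if necessary. ∎

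The next lemma turns $E$ into an equation that can be solved by inspection.

**Lemma 3.** *Assume $(H_\beta)$ and $s<1+1/\beta$. Let $r_*>1$ and $\delta_*\in(0,1]$. There exist an isometry $\iota:Y\to X$, a number $\kappa_0>0$, a first-order operator $E_0$ which is Lipschitz on bounded sets with arbitrarily small loss in $\sigma$, and local operators $\Psi^\pm$, such that*
$$E_0(\mathbf w+\iota\boldsymbol\zeta)=E_0(\mathbf w)+\kappa_0\boldsymbol\zeta .$$
*Moreover, for all $\nu>0$ and $r\le r_*$:*

1. *$\Psi^\pm$ map $B_{\nu+\delta_*}(r)$ into $B_\nu(r+1)$;*
2. *$E\circ\Psi^+=E_0$ on $B_{\nu+\delta_*}(r_*)$;*
3. *$\Psi^+\Psi^-=\Psi^-\Psi^+=\mathrm{id}$ on $B_{\nu+2\delta_*}(r_*-1)$.*

*Proof.* Put $r_1=r_*+3$, $\delta_n=\delta_*/(8(n+1)^2)$ and $\kappa_{n+1}=\kappa_n^{6/5}$. If $\kappa_0$ is small, Lemma 2 applies for every $n$ with data $(2r_1,\delta_n,\kappa_n)$ and gives operators $R_n$. We decrease $\kappa_0$ below, in a way that depends only on $r_*$, $\delta_*$ and the system.

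*Step 1: spare directions.* Take an orthonormal sequence in $\ker\mathcal A$. Since $K$ is compact, its image under $K$ tends to $0$. We can thus extract vectors $e_{n,j}$ ($n\ge0$, $j\ge1$) with $\|Ke_{n,j}\|\le2^{-n-j}\kappa_n^2$, leaving infinitely many vectors unused.

Let $Z_n$ be the closed span of $(e_{n,j})_j$. Let $X_n$ be the orthogonal complement of $\bigoplus_{k\ge n}Z_k$, and $P_n$ the orthogonal projection onto $X_n$. Then
$$\mathcal A(I-P_n)=0,\qquad\|K(I-P_n)\|\le\kappa_n^2. \tag{7}$$
Identify $Z_n$ isometrically with $X_n\times Y$, and write $(\eta_n,\zeta_n)$ for the component of $w$ in $Z_n$. Define
$$E_n(w)=E(P_nw)+\sum_{k\ge n}\kappa_k\zeta_k .$$
Let $\iota$ insert $Y$ as the coordinate $\zeta_0$. Then $E_0$ has the stated properties. By (6) and (7), $E_n\to E$ uniformly on balls, with arbitrarily small loss in $\sigma$.

*Step 2: two shears.* Fix $n$ and write $\kappa=\kappa_n$. All letters now denote jets. For $w\in B_{\nu+2\delta_n}(r_1)$ put
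$$p=P_nw,\qquad q=p+\sqrt\kappa\,\eta_n,\qquad \tilde v=R_n(q)(\kappa\zeta_n),\qquad v=P_n\tilde v,$$
$$e=E(p-v)+\kappa\zeta_n-E(P_{n+1}w).$$
Define two maps, each leaving the unlisted coordinates unchanged:
$$S_n:(p,\eta_n)\mapsto(p+v,\ \eta_n-v/\sqrt\kappa),\qquad S_n':\zeta_{n+1}\mapsto\zeta_{n+1}+e/\kappa_{n+1}.$$
The map $S_n$ preserves $q$ and $\zeta_n$, hence $v$. The quantity $e$ does not depend on $\zeta_{n+1}$. So each map is inverted exactly by reversing the sign of its increment.

Since $e(S_nw)=E(p)+\kappa\zeta_n-E(P_{n+1}S_nw)$, we obtain the exact identity
$$E_{n+1}\circ S_n'\circ S_n=E_n. \tag{8}$$

*Step 3: size of the shears.* Lemma 2 gives $\|\tilde v\|_{\nu+\delta_n}\le r_1\kappa^{9/10}$, so the increment of $S_n$ is $O(\kappa^{2/5})$. For $S_n'$ write
$$\begin{aligned}e={}&[E(p-v)-E(p)+E'(p)v]+[E'(q)-E'(p)]v+E'(q)(\tilde v-v)\\&+[\kappa\zeta_n-E'(q)\tilde v]+[E(p)-E(P_{n+1}w)].\end{aligned}$$
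We estimate the five terms in $\|\cdot\|_\nu$, up to a factor $C\delta_n^{-s}$.

- The first two are at most $\kappa^{9/5}$ and $\kappa^{7/5}$, by (6).
- The third and fifth are at most $\kappa^2$, by (6) and (7), because $\tilde v-v$ and $P_{n+1}w-p$ take values in $\ker P_n$.
- The fourth is at most $\kappa^2$, by Lemma 2.

Hence $\|e\|_\nu/\kappa_{n+1}\le C\delta_n^{-s}\kappa_n^{1/5}$. For $\kappa_0$ small, each of $S_n^{\pm1}$ and $S_n'^{\pm1}$ therefore moves the points of $B_{\nu+2\delta_n}(r_1)$ by at most $\kappa_n^{1/10}$ in $\|\cdot\|_\nu$. This holds for all $n$ and $\nu>0$. We may also assume $\sum2\kappa_n^{1/10}<1$.

*Step 4: passage to the limit.* Let $\Psi_n^+=S_{n-1}'S_{n-1}\cdots S_0'S_0$, and let $\Psi_n^-$ be the product of the inverses in the opposite order. Put $d_n=4\sum_{k<n}\delta_k<\delta_*$.

For $r\le r_*+2$, the differential operators $\Psi_n^\pm$ map $B_{\nu+d_n}(r)$ into $B_\nu(r+1)$. By the Cauchy estimates they are $r_1$-Lipschitz on $B_{\nu+d_n}(r_*+1)$. Now $\Psi_{n+1}^+=S_n'S_n\Psi_n^+$ and $\Psi_{n+1}^-=\Psi_n^-(S_n'S_n)^{-1}$. Thus
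$$\|\Psi_{n+1}^\pm w-\Psi_n^\pm w\|_\nu\le2r_1\kappa_n^{1/10}\qquad(w\in B_{\nu+\delta_*}(r_*)). \tag{9}$$
So $\Psi_n^\pm$ converge uniformly to local operators $\Psi^\pm$, which satisfy statement 1. By (8), $E_n\circ\Psi_n^+=E_0$, which gives statement 2 in the limit. The uniform Lipschitz bounds allow the limit in $\Psi_n^\pm\Psi_n^\mp=\mathrm{id}$, which gives statement 3. ∎

**Theorem 1.** *Under $(H_\beta)$, system (5) is flat in every Gevrey order $s\in(1,1+1/\beta)$. If $F$ is linear, $\Lambda$ and $\Phi$ can be chosen linear. They are then globally defined, and*
$$\Phi y=\sum_{k\ge0}\Phi_ky^{(k)},\qquad\|\Phi_k\|\le C\sigma^{sk}/k!^s.$$

*Proof.* Apply Lemma 3 with $r_*=M+3$ and $\delta_*=\delta/2$. Let $Z=(\iota Y)^\perp$, with orthogonal projection $P_Z$. The zeros of $E_0$ form the graph over $Z$ of
$$\Theta\mathbf y=\mathbf y-\kappa_0^{-1}\iota E_0(\mathbf y).$$
Set $\Lambda=P_Z\Psi^-$ and $\Phi=\Psi^+\Theta$.

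If $\mathbf w\in\mathcal S$, then $\mathbf z=\Psi^-\mathbf w$ lies in $B_{\sigma-\delta/2}(M+1)$ and $E_0(\mathbf z)=E(\mathbf w)=0$. Hence $\Theta\Lambda\mathbf w=\mathbf z$ and $\Phi\Lambda\mathbf w=\mathbf w$.

The map $\Theta$ is Lipschitz from bounded subsets of $\mathcal G_{\sigma-\delta}$ to $\mathcal G_{\sigma-3\delta/2}$. For small $\varepsilon$ it therefore sends $\mathcal O$ into $B_{\sigma-3\delta/2}(M+2)$. On $\mathcal O$, Lemma 3 gives $E\Phi=E_0\Theta=0$ and $\Lambda\Phi=P_Z\Theta=\mathrm{id}$.

If $F$ is linear, replace $\rho(\xi,g)$ by $\rho(0,g)$. Every map in the construction is then linear. The series and its bounds express the continuity of $\Phi$ on $\mathcal G_{\sigma-\delta}(Z)$. ∎

## 3. The heat and Navier–Stokes equations are flat

Fix an integer $m>d/2+2$. Let $V=H^{m-1}(\Omega)$, and let $U$ be the space of $u\in H^{m-2}(\Omega)$ supported in $\overline\omega$; both are vector-valued for (3). The compact operator $K$ extracts the state, $\theta$ or $v$.

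- For (1), take $X=(H^m\cap H_0^1)\times U$, $Y=H^{m-2}$, $\mathcal A(\theta,u)=\Delta\theta+u$ and $F(\theta)=f(\theta,\nabla\theta)$. The map $J$ is the inclusion.
- For (2), take $X=\{\theta\in H^m:\theta|_{\partial\Omega\setminus\Gamma}=0\}$ and $\mathcal A=\Delta$, with the same $Y,J,F$.
- For (3), take $X=\{v\in H^m\cap H_0^1:\operatorname{div}v=0\}\times U$ and $Y=\mathbb PH^{m-2}$, where $\mathbb P$ is the Leray projector. Take $J=\mathbb P$, $\mathcal A(v,u)=\mathbb P(\Delta v+u)$ and $F(v)=-\mathbb P\operatorname{div}(v\otimes v)$.

Since $H^{m-2}$ is an algebra, $F$ has the required properties. For (1) and (3), $\ker\mathcal A$ contains the pairs $(\varphi,-\Delta\varphi)$ with $\varphi\in C_c^\infty(\omega)$, divergence-free for (3). For (2) it contains the harmonic functions with boundary data in $C_c^\infty(\Gamma)$. It remains to verify $(H_\beta)$, with $\beta=1$ in the heat case and $\beta=4$ in the Stokes case.

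Fix a ball $\mathcal B\Subset\omega$. In the heat case a *test function* is a smooth $\varphi$ on $[0,T]\times\overline\Omega$ which vanishes on $\partial\Omega$ and on $\mathcal B$. In the Stokes case it is a pair $(\varphi,\pi)$, where $\varphi$ is such a vector field, $\operatorname{div}\varphi=0$, and $\pi$ is smooth and vanishes on $\mathcal B$. Write
$$\mathcal P\varphi=-\varphi_t-\Delta\varphi+\nabla\pi,$$
with $\pi=0$ in the heat case.

We use two published Carleman estimates. Let $\eta^0$ be smooth, positive in $\Omega$ and zero on $\partial\Omega$, with all its critical points in $\mathcal B$. Put
$$\mu=e^{\lambda\eta^0},\qquad\tau(t)=S\Big(\frac{T}{t(T-t)}\Big)^\beta,\qquad W_0=e^{\tau(\mu-c_\lambda)}.$$
There are $C,\lambda_0$ such that, for each $\lambda\ge\lambda_0$, there are $c_\lambda>\max\mu$ and $S_\lambda\ge1$ for which the following hold when $S\ge S_\lambda$ and $T\le1$.

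First, for smooth $\varphi$ vanishing on $\partial\Omega$ and on $\mathcal B$,
$$\iint W_0^2\big(\lambda^2\tau\mu|\nabla\varphi|^2+\lambda^4\tau^3\mu^3|\varphi|^2\big)\le C\iint W_0^2|\varphi_t+\Delta\varphi|^2. \tag{10}$$
This is due to Fursikov and Imanuvilov (1996). For the dependence on $T$, see Fernández-Cara and Guerrero (2006) when $\beta=1$, and Fernández-Cara et al. (2004) when $\beta=4$.

Second, by Imanuvilov and Puel (2003), if $\pi$ vanishes on $\mathcal B$ and $\Delta\pi=\operatorname{div}G$, then for every number $\tau\ge S_\lambda$,
$$\int_\Omega e^{2\tau\mu}|\nabla\pi|^2\le C\Big(\tau\int_\Omega e^{2\tau\mu}\mu|G|^2+\tau^{1/2}e^{2\tau}\|\pi\|_{H^{1/2}(\partial\Omega)}^2\Big). \tag{11}$$

**Lemma 4.** *For every $L>0$ there is $C$ with the following property. For each $T\in(0,1]$ there is a weight $0<W\le1$ on $(0,T)\times\Omega$, with $W\ge e^{-C/T^\beta}$ for $t\in[T/4,3T/4]$, such that all test functions satisfy*
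$$L\big(\|W\varphi\|_{L^2}+\|W\nabla\varphi\|_{L^2}\big)\le\|W\mathcal P\varphi\|_{L^2}.$$

*Proof.* In the heat case take $W=W_0$ in (10), with $\lambda$ large.

In the Stokes case we follow the pressure estimate of Fernández-Cara et al. (2004). Put $G=\mathcal P\varphi$, so that $\Delta\pi=\operatorname{div}G$, and put $z(t)=\tau^{1/4}e^{\tau(1-c_\lambda)}$. Let $I$ be the left side of (10). By (10), (11) and the trace and Poincaré inequalities,
$$I\le C\iint W_0^2\tau\mu|G|^2+C\iint z^2|\nabla\pi|^2 .$$
The pair $(z\varphi,z\pi)$ solves the backward Stokes system with source $zG-z'\varphi$, and vanishes at $t=0,T$. The $L^2$ maximal regularity estimate, whose constant is independent of $T$, gives
$$\iint z^2|\nabla\pi|^2\le C\iint\big(z^2|G|^2+|z'|^2|\varphi|^2\big).$$
We have $z^2\le W_0^2\tau\mu$. Also $|\tau'|\le4S^{-1/4}\tau^{5/4}$, so that $|z'|^2\le16c_\lambda^2S^{-1/2}\tau^3W_0^2$. For large $S$ the last term is absorbed by $I$. Thus $I\le C\iint W_0^2\tau\mu|G|^2$, with $C$ independent of $\lambda$. Take $\lambda$ large, then $S$ large, and let $W$ be a constant multiple of $W_0(\tau\mu)^{1/2}$. ∎

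**Lemma 5.** *Let $\mathcal B\subset\mathcal B_1\Subset\mathcal B_2\Subset\omega$ be concentric balls, and let $j\ge0$. Suppose $\psi\in L^2(\Omega)$ and $h\in H^{j-1}(\Omega\setminus\overline{\mathcal B_1})$ satisfy*
$$\int\psi\cdot(-\Delta\varphi+\nabla\pi)=\langle h,\varphi\rangle$$
*for all time-independent test functions vanishing on $\mathcal B_1$. Then a fixed linear cutoff of $\psi$ gives $\tilde\psi\in H^{j+1}\cap H_0^1(\Omega)$, equal to $\psi$ outside $\mathcal B_2$ and divergence-free in the Stokes case, with*
$$\|\tilde\psi\|_{H^{j+1}}\le C(\|h\|_{H^{j-1}}+\|\psi\|_{L^2}).$$

*Proof.* We treat the Stokes case; in the heat case drop the pressures and the divergence constraint. Interior regularity for $\Delta$, applied to $\operatorname{curl}\psi$ and combined with $\operatorname{div}\psi=0$, gives the estimate on compact subsets of $\Omega\setminus\overline{\mathcal B_1}$. It also gives a pressure $p\in H^j_{\rm loc}$ there.

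Let $\chi$ vanish near $\overline{\mathcal B_1}$ and equal 1 outside a compact subset of $\mathcal B_2$. The test function $(0,\chi)$ shows that $\int\psi\cdot\nabla\chi=0$. Bogovskii's operator then solves $\operatorname{div}b=\psi\cdot\nabla\chi$ with $b$ supported in a shell inside $\mathcal B_2\setminus\overline{\mathcal B_1}$. Put $\tilde\psi=\chi\psi-b$. Then $-\Delta\tilde\psi+\nabla(\chi p)=\tilde h$ in $\Omega$, where $\tilde h\in H^{j-1}(\Omega)$ equals $h$ outside $\mathcal B_2$.

Any smooth pair $(\varphi,\pi)$ with $\operatorname{div}\varphi=0$ and $\varphi|_{\partial\Omega}=0$ splits into two such pairs, one compactly supported in $\Omega$ and one vanishing on $\mathcal B_2$. To see this, cut off a local potential of $\varphi$. So $\tilde\psi$ is a very weak solution of the Dirichlet Stokes problem with source $\tilde h$. By uniqueness it is the variational solution, and the classical Stokes estimates apply (Galdi 2011). ∎

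**Lemma 6.** *Systems (1) and (2) satisfy $(H_1)$, and system (3) satisfies $(H_4)$.*

*Proof.* We begin with (1) and (3). Only the state component of the curve $\xi$ matters, and we call it $\xi$ too. The transpose of the linearized equation is $\mathcal P+Q_\xi$, where
$$Q_\xi\varphi=-\partial_1f(\xi,\nabla\xi)\varphi+\operatorname{div}\big(\partial_2f(\xi,\nabla\xi)\varphi\big)\qquad\text{or}\qquad Q_\xi\varphi=-(\nabla\varphi+\nabla\varphi^{\mathsf T})\xi .$$
Since $H^m\subset C^2$, we have $|Q_\xi\varphi|\le C_M(|\varphi|+|\nabla\varphi|)$ whenever $\|\xi\|_{H^m}<M$. Take $W$ from Lemma 4 with $L=2C_M$.

*Step 1: duality.* Let $\xi$ and $g$ be continuous on $[0,T]$, with $\sup\|\xi\|_{H^m}<M$. In $\mathcal H=L^2(W^2\,dx\,dt)$ consider the maps
$$\Sigma_\xi:\mathcal P\varphi\mapsto Q_\xi\varphi,\qquad \ell_g:\mathcal P\varphi\mapsto\frac2T\int_{T/4}^{3T/4}\!\!\int_\Omega g\cdot\varphi .$$
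By Lemma 4 they are well defined, with $\|\Sigma_\xi\|\le1/2$ and $\|\ell_g\|\le e^{C/T^\beta}\sup\|g\|_{L^2}$. Extend them by continuity, and by zero on the orthogonal complement of the range of $\mathcal P$.

The functional $\ell_g(I+\Sigma_\xi)^{-1}$ is integration against some $z[\xi,g]\in L^2((0,T)\times\Omega)$. This function is holomorphic in $\xi$, linear in $g$, and of norm at most $2\|\ell_g\|$. For all test functions,
$$\iint z[\xi,g]\cdot(\mathcal P+Q_\xi)\varphi=\frac2T\int_{T/4}^{3T/4}\!\!\int_\Omega g\cdot\varphi . \tag{12}$$

*Step 2: averaging over translations.* Now let $|\xi|_{3T}<M$ and $|g|_{3T}<\infty$. The map $a\mapsto z_a=z[\xi(a+\cdot),g(a+\cdot)]$ is holomorphic and bounded for $|a|<2T$. Write $z_a=\sum a^kz^{(k)}$ and set
$$\psi(t)=\int_0^Tz_{t-t'}(t')\,dt':=\sum_k\int_0^T(t-t')^kz^{(k)}(t')\,dt' .$$
By the Cauchy estimates, $\psi$ is holomorphic for $|t|<T/2$ with values in $L^2(\Omega)$, and is bounded there by $e^{C/T^\beta}|g|_{3T}$. It depends holomorphically on $(\xi,g)$. Translating polynomial data in time translates $\psi$.

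Let $\varphi$ be a test function with compact time support in $(-T/2,T/2)$. Apply (12) to $z_a$ and $\varphi(a+\cdot)$, and integrate over $a$. This gives
$$\iint\psi\cdot(\mathcal P+Q_\xi)\varphi=\iint g\cdot\varphi .$$
So $\psi(t)$ satisfies the hypothesis of Lemma 5 with $h=g-\psi_t-Q_\xi^{\mathsf T}\psi$. This holds for real $t$, and for complex $t$ by analytic continuation.

*Step 3: regularity.* Suppose $\psi$ is bounded in $H^j$ outside a ball, for $t$ in a disc, with $j<m$. Then $h$ is bounded in $H^{j-1}$ outside that ball, on a smaller disc, at the price of a factor $C/T$. Lemma 5 gains one derivative.

After $m$ steps, with balls increasing inside $\omega$, we obtain $\tilde\psi(t)\in H^m\cap H_0^1$ for $t$ near $0$. It solves the linearized equation outside a ball $\mathcal B'\Subset\omega$. Both $\tilde\psi(0)$ and $\tilde\psi_t(0)$ are bounded in $H^m$ by $e^{C/T^\beta}|g|_{3T}$.

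Put $k=\tilde\psi_t-\Delta\tilde\psi+Q_\xi^{\mathsf T}\tilde\psi-g\in H^{m-2}$. In the heat case take $u=k$. In the Stokes case $k=-\nabla p$ outside $\mathcal B'$, with $p\in H^{m-1}$ of mean zero there. Extend $p$ to $\Omega$ by a fixed linear operator and take $u=k+\nabla p$. In both cases $u\in U$ and $E'(\xi)(\tilde\psi,u)=g$.

Set $\rho(\xi,g)=(\tilde\psi(0),u(0))$. This map is locally bounded in $X$ and holomorphic in a weaker norm, hence holomorphic in $X$. The cutoff and the extension act at each time separately, so they commute with time translations. This proves $(H_\beta)$, with $3T$ in place of $T$.

*Step 4: boundary control.* Enlarge $\Omega$ across $\Gamma$ to a smooth domain $\tilde\Omega$ with $\partial\Omega\setminus\Gamma\subset\partial\tilde\Omega$, and choose $\omega\Subset\tilde\Omega\setminus\overline\Omega$. Extend $\xi$ and $g$ by fixed linear operators. Steps 1–3 use no boundary condition on $\xi$, so they apply in $\tilde\Omega$. Restrict the resulting state to $\Omega$. ∎

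Theorem 1 and Lemma 6 give the main result.

**Theorem 2.** *For every $\Omega$, $\omega$, $\Gamma$ and $f$ as in section 1, the semilinear heat equations (1) and (2) are flat in every Gevrey order $s\in(1,2)$. The Navier–Stokes system (3) is flat in every Gevrey order $s\in(1,5/4)$.*

## 4. Null controllability

Flatness reduces motion planning to interpolation between flat outputs.

**Lemma 7.** *Let (5) be flat in Gevrey order $s$. Let $M>0$, $\sigma\in(0,1]$ and $\beta>1/(s-1)$. There is $C$ with the following property. Suppose $T\le1$ and $w^0,w^1$ are trajectories on $[0,T]$ with*
$$\|w^0\|_\sigma,\ \|w^1\|_\sigma<M,\qquad\|w^0-w^1\|_\sigma\le e^{-C/T^\beta}.$$
*Then some Gevrey trajectory, bounded by $M+3$ in $X$, equals $w^0$ near $t=0$ and $w^1$ near $t=T$.*

*Proof.* Let $\phi$ be Gevrey of order $s-1/\beta>1$, equal to 1 near $0$ and to 0 near $1$. Then
$$\|\phi(\cdot/T)\|_\sigma\le C_1\sum_k\frac{(C_1/T)^k}{k!^{1/\beta}}\le e^{C_2/T^\beta}.$$
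Take $\delta=\sigma/4$. By the Cauchy estimates, $\Lambda$ is Lipschitz from $B_\sigma(M)$ to $\mathcal G_{\sigma-\delta}(Z)$. For large $C$ the jets of
$$y=\Lambda w^1+\phi(\cdot/T)\,(\Lambda w^0-\Lambda w^1)$$
therefore lie in $\mathcal O$. The trajectory $\Phi y$ has the required values near both ends, because $\Phi$ is local. ∎

Consider now $\dot z=Az+Bu$ on a separable Hilbert space $H$. We assume that $A$ generates an analytic semigroup and has compact resolvent. We also assume that $B:U\to H$ is bounded, with $U$ an infinite-dimensional separable Hilbert space.

This is (5) with $X=D(A)\times U$, $V=Y=H$, $K(z,u)=z$, $J=I$, $\mathcal A(z,u)=Az+Bu$ and $F=0$. The kernel of $\mathcal A$ is infinite-dimensional because $A$ is Fredholm.

Let $c(T)\in[0,\infty]$ be the $L^2$ cost of steering the unit ball of $H$ to $0$ in time $T$. Let $\beta_*\in[0,\infty]$ be the infimum of the $\beta>0$ for which $c(T)\le e^{C/T^\beta}$ on $(0,1]$, for some $C$.

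**Theorem 3.** *This system is flat in Gevrey order $s$ if $1<s<1+1/\beta_*$, and is not if $s>1+1/\beta_*$.*

*Proof.* Assume $c(T)\le e^{C/T^\beta}$. Let $(z_a,u_a)$ be the trajectory from $a\in H$ to $0$ on $[0,T]$ whose control has minimal norm; it is linear in $a$. For $g=\sum g_it^i$ set
$$\rho(g)=\sum_i\int_0^T(-t)^i\big(z_{g_i}(t),u_{g_i}(t)\big)\,dt .$$
Integrate the state equation against $(-t)^i$. This shows that the $i$-th term lies in $X$, with norm at most $(1+i/T)T^ie^{C'/T^\beta}\|g_i\|$. So $\|\rho(g)\|\le e^{C''/T^\beta}|g|_{2T}$. The same integration by parts shows that $\rho(g(t+\cdot))$ solves $\dot z=Az+Bu+g$ for polynomial $g$. Thus $(H_\beta)$ holds and Theorem 1 applies.

Conversely, assume flatness in order $s$ and let $\beta>1/(s-1)$. As in Martin et al. (2013), we first let the system evolve freely and then switch off the flat output. On $[T/2,T]$, analyticity bounds the trajectory $w^0=(e^{tA}z_0,0)$ by
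$$\|w^0\|_1\le\|z_0\|\sum_k\frac{(C/T)^{k+1}(k+1)!}{k!^s}\le e^{C'/T^\beta}\|z_0\|.$$
If $\|z_0\|\le e^{-C''/T^\beta}$, Lemma 7 with $M=1$ joins $w^0$ to $w^1=0$ with a control bounded by 4. By linearity $c(T)\le4e^{C''/T^\beta}$. Hence $\beta_*\le1/(s-1)$. ∎

For (1) with $f=0$ and $\overline\omega\ne\overline\Omega$, Miller (2004) proved that $c(T)\ge e^{c_0/T}$ for small $T$, with $c_0>0$. The second half of the proof works equally in the spaces of section 3, where free solutions are also analytic in time. So this equation is not flat in any order $s>2$, and the bound 2 in Theorem 2 cannot be raised. We do not decide the endpoint $s=2$, and we do not claim that $5/4$ is optimal for (3).

## 5. Truncation estimates

The parameterization $\Phi$ involves infinitely many derivatives. Stopping the iteration of Lemma 3 after finitely many steps gives an exponentially accurate approximation of finite order.

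**Theorem 4.** *In Theorems 1 and 2 there are $C,c>0$ with the following property. For every $N\ge1$ there is a differential operator $\Phi^{(N)}$ of order at most $N$ such that*
$$\|\Phi\mathbf y-\Phi^{(N)}\mathbf y\|_{\sigma-2\delta}+\|E(\Phi^{(N)}\mathbf y)\|_{\sigma-3\delta}\le Ce^{-cN}\qquad(\mathbf y\in\mathcal O).$$

*Proof.* By Lemma 2, $S_k$ and $S_k'$ have order $O(\log(1/\kappa_k))$. These logarithms grow geometrically with ratio $6/5$, so $\Psi_n^+\Theta$ has order at most $C_1\log(1/\kappa_n)$. By (9), $\|\Phi\mathbf y-\Psi_n^+\Theta\mathbf y\|_{\sigma-2\delta}\le C\kappa_n^{1/10}$. By (6) and $E\Phi=0$, the residual obeys a bound of the same form.

Take $\Phi^{(N)}=\Psi_n^+\Theta$, with $n$ the largest integer such that $C_1\log(1/\kappa_n)\le N$. Then $\log(1/\kappa_n)\ge5N/(6C_1)$. For the finitely many $N$ with no such $n$, take $\Phi^{(N)}=\Theta$ and increase $C$. ∎

The constants come from Carleman estimates and may be very large. We make no claim about numerical efficiency.

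## References

- Fattorini, H., Russell, D. (1971). *Arch. Rational Mech. Anal.* 43, 272–292.
- Fernández-Cara, E., Guerrero, S. (2006). Global Carleman inequalities for parabolic systems and applications to controllability. *SIAM J. Control Optim.* 45.
- Fernández-Cara, E., Guerrero, S., Imanuvilov, O., Puel, J.-P. (2004). Local exact controllability of the Navier–Stokes system. *J. Math. Pures Appl.* 83, 1501–1542.
- Fliess, M., Lévine, J., Martin, P., Rouchon, P. (1995). *Internat. J. Control* 61, 1327–1361.
- Fursikov, A., Imanuvilov, O. (1996). *Controllability of Evolution Equations.* Seoul National University.
- Galdi, G. (2011). *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed. Springer.
- Gromov, M. (1986). *Partial Differential Relations*, §2.3. Springer.
- Imanuvilov, O., Puel, J.-P. (2003). Global Carleman estimates for weak solutions of elliptic nonhomogeneous Dirichlet problems. *Int. Math. Res. Not.* 16, 883–913.
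- Laroche, B., Martin, P., Rouchon, P. (2000). *Internat. J. Robust Nonlinear Control* 10, 629–643.
- Laurent, C., Rosier, L. (2020). Exact controllability of semilinear heat equations in spaces of analytic functions. *Ann. Inst. H. Poincaré C* 37; arXiv:1812.06637.
- Lebeau, G., Robbiano, L. (1995). *Comm. Partial Differential Equations* 20, 335–356.
- Lynch, A., Rudolph, J. (2002). *Internat. J. Control* 75, 1219–1230.
- Martin, P., Rosier, L., Rouchon, P. (2013). Null controllability of the 1D heat equation using flatness. arXiv:1303.2344.
- Martin, P., Rosier, L., Rouchon, P. (2014). *Automatica* 50, 3067–3076.
- Martin, P., Rosier, L., Rouchon, P. (2016). *SIAM J. Control Optim.* 54, 198–220.
- Meurer, T. (2011). *Automatica* 47, 935–949.
- Miller, L. (2004). Geometric bounds on the growth rate of null-controllability cost for the heat equation in small time. *J. Differential Equations* 204, 202–226.
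- Moser, J. (1966). *Ann. Scuola Norm. Sup. Pisa* 20, 265–315.
- Schörkhuber, B., Meurer, T., Jüngel, A. (2013). *IEEE Trans. Automat. Control* 58, 2277–2291.
- Woittennek, F., Mounier, H. (2010). *SIAM J. Control Optim.* 48, 3882–3902.
- Zehnder, E. (1975). *Comm. Pure Appl. Math.* 28, 91–140.
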